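\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\area}{\operatorname{\texttt{area}}}
\newcommand{\dinv}{\operatorname{\texttt{dinv}}}
\newcommand{\bounce}{\operatorname{\texttt{bounce}}}
\newcommand{\PF}{\operatorname{PF}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\fa{\mathfrak{a}}
\def\fc{\mathfrak{c}}
\def\fg{\mathfrak{g}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
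\def\greg{\mathfrak{g}^{\mathrm{reg}}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cC{\mathcal{C}}
\def\OO{\mathbb{O}}
\def\tN{\widetilde{N}}
\def\eps{\varepsilon}

\title{Dinv and Area for Cherednik modules and torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On ordinary parking functions, dinv and area record the two gradings of the space of diagonal harmonics. For a general coprime pair $(m,n)$, two conjectures say what these statistics should measure. The conjecture of Gorsky--Negu\c{t} concerns the finite-dimensional irreducible module of the rational Cherednik algebra. The conjecture of Oblomkov--Rasmussen--Shende concerns the Hilbert schemes of the curve $x^m=y^n$.

We prove both for all coprime $(m,n)$, by showing that the series of the rational shuffle theorem gives: i) the bigraded Frobenius series of the Cherednik module, filtered by powers of the ideal of symmetric polynomials; ii) the Betti numbers of all parabolic Hilbert schemes of the curve. With Mellit's computation of Khovanov--Rozansky homology, ii) establishes the Oblomkov--Rasmussen--Shende conjecture for every torus knot, in all three gradings.
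\end{abstract}

\maketitle

\noindent
{\small\emph{Mathematics subject classification}: Primary 05E10; Secondary 05A19, 14C05, 20C08, 57K18.}

\noindent
{\small\emph{Keywords}: rational parking functions; rational Cherednik algebra; Hilbert schemes; torus knots.}

\section{Introduction}

By a theorem of Haiman \cite{Hai}, the space of diagonal harmonics has bigraded Frobenius series $\nabla e_n$. By the shuffle theorem \cite{CM}, the same series counts parking functions by $\dinv$ and $\area$. The two statistics are therefore the two degrees of a natural $S_n$-module. Their combinatorics has since gone much further. The sweep map \cite{ALW} is defined on very general paths, and Xin and Zhang \cite{XZ} worked out $\dinv$, $\area$ and $\bounce$ for $\vec k$-Dyck paths. For ordinary Dyck paths the $q,t$-symmetry now has bijective proofs \cite{Haw,BHLY}. Xin and Zhang point to rational Dyck paths as a family whose statistics are still poorly understood.

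For coprime $m,n$, Mellit's rational shuffle theorem \cite{Mel1} evaluates the $(\dinv,\area)$ series of parking functions in the $m\times n$ rectangle. It does not identify a module. Two conjectures address this.
\begin{enumerate}
\item[i)] Gorsky and Negu\c{t} \cite[Section 5]{GN} conjectured that the series is the bigraded Frobenius series of the finite-dimensional irreducible module $L_{m/n}$ of the rational Cherednik algebra, filtered as in \cite{GORS}.
\item[ii)] Oblomkov, Rasmussen and Shende \cite{ORS} conjectured that the nested Hilbert schemes of a plane curve singularity compute the Khovanov--Rozansky homology of its link. The link of $x^m=y^n$ is a torus knot, whose homology is given by the hook coefficients of the same series \cite{Mel2}. Kivinen and Trinh \cite{KT} proposed a parabolic refinement that involves all the coefficients.
\end{enumerate}
For $m\equiv1\pmod n$, conjecture i) rests on \cite{Hai,Go,GS}. The strongest general result is due to Ma \cite{Ma}, who settled the isotypic components of hook shape, and the whole module when $m$ is large compared with $n$. See \cite{BHM} for a recent extension of that method to torus links. To our knowledge, conjecture ii) for torus knots was known when $\min(m,n)\le3$ \cite{ORS,KT}, and in the lowest $a$-degree by combining \cite{OY} with \cite{Ma}.

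We prove i) and ii) for all coprime $m,n$. The proof of i) uses the Hodge filtration on a cuspidal $\cD$-module, an idea we take from Ma. Ma works on $\mathfrak{sl}_n$, where the hook components are visible. We work on $\mathfrak{sl}_m$, where the construction of Calaque--Enriquez--Etingof \cite{CEE} (see also \cite{EGL}) sees every component, and we show that the Hodge filtration becomes the filtration by powers of an ideal. The proof of ii) is inspired by the use of Chern classes in \cite{OY,GSV}. Chern classes turn i) into an inequality between Betti numbers, and the $q,t$-symmetry forces equality.

\subsection{Rational Dyck paths and parking functions}
Throughout, $m$ and $n$ are coprime positive integers, $\N=\{0,1,2,\dots\}$, and
$$\delta=(m-1)(n-1)/2.$$
An $(m,n)$-Dyck path $D$ goes from $(0,0)$ to $(m,n)$ by unit north steps $S$ and unit east steps $W$, staying weakly above the diagonal. The point $(i,j)$ has rank $mj-ni$, and $r(A)$ denotes the starting rank of a step $A$. Let $\area(D)$ be the number of complete cells between $D$ and the diagonal. As in \cite{GX}, put
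$$\dinv(D)=\#\{(W,S): W\text{ precedes }S,\ 0<r(W)-r(S)<m+n\}.$$

A parking function $(D,w)$ labels the north steps of $D$ by positive integers $w(S)$ that increase strictly up each column. Following \cite{BGLX}, put
$$\dinv(D,w)=\dinv(D)-\#\{(S,S'): 0<r(S')-r(S)<m,\ w(S)\ge w(S')\},$$
$$\PF(q,t)=\sum_{(D,w)}q^{\dinv(D,w)}t^{\area(D)}\prod_S z_{w(S)}.$$
This is a symmetric function of degree $n$ in $z_1,z_2,\dots$. We write $\omega$ for the involution exchanging $e_k$ and $h_k$, and $\langle\,,\rangle$ for the Hall inner product. For instance, when $(m,n)=(3,2)$ the paths $SSWWW$ and $SWSWW$ contribute $te_2$ and $qe_2+h_2$, so $\omega\PF=(q+t)s_2+s_{11}$.

Section \ref{s-main} defines the module and the Hilbert schemes, and states Theorems \ref{t-ring} and \ref{t-curve}. These are proved in Sections \ref{s-ring} and \ref{s-curve}, respectively. Section \ref{s-summ} lists what remains open and ends with a conjecture.

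\section{The module and the Hilbert schemes}\label{s-main}

\subsection{The module}
Let $p_k=x_1^k+\dots+x_n^k$. Define polynomials $c_k$ and $f_i$ by
$$\prod_{j=1}^n(1-yx_j)^{m/n}=\sum_{k\ge0}c_ky^k,\qquad f_i=\sum_{k=0}^mc_kx_i^{m-k},$$
and put
$$L=\C[x_1,\dots,x_n]/(p_1,f_1,\dots,f_n),\qquad \fa=(p_1,\dots,p_n).$$
The graded ring $L$ is the Cherednik module $L_{m/n}$; see \cite{BEG,CE}. We will only use the definition just given. Let $L^j_d$ be the degree $d$ part of the $S_n$-module $\fa^jL/\fa^{j+1}L$. The algebraic filtration of \cite{GORS} is obtained from the ideals $\fa^jL$ by taking orthogonal complements for an invariant form and reindexing. Its graded pieces are therefore the duals of the $L^j_d$.

\begin{theo}\label{t-ring}
For all coprime $m,n$ we have
$$\sum_{j,d}\Frob(L^j_d)\,q^{\delta+j-d}\,t^{j}=\omega\PF(q,t).$$
\end{theo}

So $\area$ corresponds to the order of vanishing $j$ along $\fa$, and $\dinv$ corresponds to $\delta+j-d$. For $(m,n)=(3,2)$ we have $L=\C[x_1]/(x_1^3)$ and $\fa L=(x_1^2)$. The elements $1,x_1,x_1^2$ contribute $qs_2$, $s_{11}$, $ts_2$, as they should.

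\subsection{The Hilbert schemes}
Let $R=\C[[s^m,s^n]]$ be the local ring of the curve, and let $\nu=(\nu_1,\dots,\nu_r)$ be a composition of $n$. The parabolic Hilbert scheme $\Hilb^\nu_k$ is the projective variety of chains of ideals
$$R\supseteq I_0\supset I_1\supset\dots\supset I_r=s^nI_0,\qquad \dim R/I_0=k,\quad \dim I_{i-1}/I_i=\nu_i.$$
For $\nu=(n)$ this is the usual punctual Hilbert scheme. We call $R/I_0$ and $I_{i-1}/I_i$ the tautological bundles. The odd cohomology of $\Hilb^\nu_k$ vanishes (Proposition \ref{p-RR}), and we put
$$H^\nu_k(u)=\sum_i u^i\dim H^{2i}(\Hilb^\nu_k,\C).$$

\begin{theo}\label{t-curve}
For all coprime $m,n$ and every composition $\nu$ of $n$, we have
$$\sum_{k\ge0}H^\nu_k(u)\,q^k=\frac{(qu)^\delta}{1-q}\,\Big\langle\omega\PF\Big(\frac1{qu},\,q\Big),\,h_\nu\Big\rangle .$$
Moreover, the ring $H^*(\Hilb^\nu_k,\C)$ is generated by the Chern classes of the tautological bundles.
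\end{theo}

Let $C^{[k,k+l]}$ be the variety of pairs of ideals $I\supseteq I'\supseteq (s^m,s^n)I$ of $R$ with colengths $k$ and $k+l$. Write $[\,\cdot\,]$ for the virtual Poincar\'e polynomial, normalized by $[\mathbb{A}^1]=u$.

\begin{cor}\label{c-ORS}
For all coprime $m,n$ we have
$$\sum_{k,l}q^ka^lu^{\binom l2}\big[C^{[k,k+l]}\big]=\frac{(qu)^\delta}{1-q}\sum_{l}a^l\Big\langle\omega\PF\Big(\frac1{qu},\,q\Big),\,e_lh_{n-l}\Big\rangle .$$
\end{cor}

After the substitution $(q,a,u)\mapsto(q^2,a^2t,t^2)$, the left side is the series of \cite{ORS}, up to a monomial factor. By \cite{Mel2}, the right side is the Poincar\'e series of the Khovanov--Rozansky homology of the $(m,n)$ torus knot; see \cite{KT} for a comparison of the normalizations. Thus Corollary \ref{c-ORS} is the Oblomkov--Rasmussen--Shende conjecture for torus knots. For the trefoil, both sides equal $(1+a)(1+q^2u+aqu)/(1-q)$.

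\begin{proof}[Proof of Corollary \ref{c-ORS}]
We follow the reduction in \cite{KT}. Let $Y_{k,\mu}\subseteq\Hilb^{(n)}_k$ be the locus where $s^m$ has Jordan type $\mu$ on $I/s^nI$. Over $Y_{k,\mu}$, both $\Hilb^\nu_k$ and $C^{[k,k+l]}$ are Zariski locally trivial. The fibers are a variety of $s^m$-stable flags and the Grassmannian $\mathrm{Gr}(l,\ell(\mu))$, respectively.

Let $\widetilde H_\mu$ be the modified Hall--Littlewood function with parameter $u$, normalized by $\widetilde H_{(n)}=s_n$. By \cite[Chapter III]{Mac}, the first fiber has Poincar\'e polynomial $\langle\widetilde H_\mu,h_\nu\rangle$, and
$$\langle\widetilde H_\mu,e_lh_{n-l}\rangle=u^{\binom l2}\,[\mathrm{Gr}(l,\ell(\mu))].$$
The $h_\nu$ span the symmetric functions of degree $n$. Hence Theorem \ref{t-curve} says that
$$\sum_{k,\mu}q^k[Y_{k,\mu}]\,\widetilde H_\mu=\frac{(qu)^\delta}{1-q}\,\omega\PF\Big(\frac1{qu},\,q\Big).$$
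Now pair with $\sum_la^le_lh_{n-l}$.
\end{proof}

\section{Proof that the module gives dinv and area}\label{s-ring}

If $m=1$, then $L=\C$ and $\PF=e_n$. So we assume $m\ge2$. Put
$$\eps_i=\lceil in/m\rceil-in/m,\qquad b_i=n/m+\eps_i-\eps_{i-1},\qquad z^b=z_1^{b_1}\cdots z_m^{b_m}.$$
Then $\eps_0=\eps_m=0$, and coprimality gives $0<\eps_i<1$ for $0<i<m$. Let
$$\sigma(g)=\sum_{w\in S_m}w\Big(\frac{g}{\prod_{i<j}(1-z_j/z_i)}\Big)$$
be the Weyl symmetrizer in $z_1,\dots,z_m$, and define
$$\cH=\sigma\Big(\frac{z^b\prod_{i+1<j}(1-qt\,z_i/z_j)}{\prod_{i<j}(1-qz_i/z_j)(1-tz_i/z_j)}\Big).$$
This is a power series in $q,t$ whose coefficients are virtual characters of $GL_m$. Let $\cH_{\rm pol}$ be the result of keeping only the polynomial irreducible characters. We quote the rational shuffle theorem in the following form.

\begin{theo}[\cite{Mel1}; {\cite[Corollary 3.7.2 and Theorem 5.5.1]{BHMPS}}]\label{t-shuffle}
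The function $\omega\PF$ involves only Schur functions with at most $m$ rows, and its evaluation at $z_1,\dots,z_m$ is $\cH_{\rm pol}$. In particular $\PF(q,t)=\PF(t,q)$.
\end{theo}

\subsection{The cuspidal module}
Let $G=SL_m$, $\fg=\mathfrak{sl}_m$ and $V=\C^m$. We say that a $G$-module has \emph{degree $n$} if each central element $\zeta$ acts by $\zeta^n$. Such a module extends uniquely to $GL_m$ with every scalar $\zeta$ acting by $\zeta^n$, and its character is taken in this sense.

Let $\greg\subset\fg$ be the open set of regular matrices, and let $\OO$ be the regular nilpotent orbit. Write the characteristic polynomial as $a(x)=x^m+a_2x^{m-2}+\dots+a_m$. Put $A=\C[a_2,\dots,a_m]$, $\fc=\operatorname{Spec}A$ and $\fm=(a_2,\dots,a_m)$. The map $\greg\to\fc$ is smooth, and $\fm$ generates the ideal of $\OO$ in $\greg$.

Let $B\subset G$ be the lower triangular subgroup, and let $\fn$ consist of the strictly lower triangular matrices. The Springer map $\pi:\tN=G\times^B\fn\to\fg$ is projective, and $\tN$ has dimension $e=m(m-1)$. The matrix entry in position $(i+1,i)$ is a function on $\fn$ of weight $z_i/z_{i+1}$, and it cuts out a smooth divisor $E_i\subset\tN$. The divisor $E=\sum E_i$ has simple normal crossings, and $\pi$ identifies its complement with $\OO$.

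Let $\overline\cL$ be the pullback to $\tN$ of the homogeneous line bundle on $G/B$ whose fiber at $B$ has weight $z^b$. On the torus of $G$ we have $z^{mb}=\prod_i(z_i/z_{i+1})^{m\eps_i}$. Hence $\overline\cL^{\otimes m}=\mathcal O(-\sum m\eps_iE_i)$. The usual derivative on this ideal sheaf induces a logarithmic connection on $\overline\cL$, with residue $\eps_i$ along $E_i$. Its restriction $\cL$ to $\OO$ is a $G$-equivariant flat line bundle with finite monodromy, whose space of sections has degree $n$.

Consider the logarithmic de Rham complex $\cC$, with terms and filtration
$$\cC^{-r}=\Omega^{e-r}_{\tN}(\log E)\otimes\overline\cL\otimes\pi^*\cD_\fg,\qquad F_j\cC^{-r}=\Omega^{e-r}_{\tN}(\log E)\otimes\overline\cL\otimes\pi^*F_{j-r}\cD_\fg .$$
Here $0\le r\le e$, and $\cD_\fg$ is filtered by order. We identify left and right $\cD_\fg$-modules by the constant volume form. The next proposition collects what we need from Saito's theory; compare \cite{Ma}.

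\begin{prop}\label{p-saito}
The complex $R\pi_*\cC$ is the $\cD$-module direct image of $\cL$ under $\iota:\OO\to\fg$. It has a single cohomology sheaf $\cM$, in degree $0$. Let $M=\Gamma(\fg,\cM)$, with the induced filtration $F$.
\begin{enumerate}
\item[(a)] $M=\Gamma(\greg,\cM)$, and on $\greg$ the subsheaf $F_j\cM$ consists of the sections killed by $\fm^{j+1}$.
\item[(b)] The hypercohomology of $\gr\cC$ is $\gr M$ in degree $0$, and vanishes in other degrees.
\item[(c)] $\gr M$ is a finitely generated Cohen--Macaulay $\C[\fg\times\fg^*]$-module of dimension $m^2-1$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\cL$ has finite monodromy, it is a direct summand of a polarizable variation of Hodge structure of type $(0,0)$. No residue is an integer, so its $!$-extension and $*$-extension to $\tN$ coincide. This extension is therefore a summand of a pure Hodge module. The logarithmic complex computes it together with its Hodge filtration \cite[Proposition 3.11]{Sa2}.

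As $\pi$ is proper, it follows that $\iota_!\cL=\iota_*\cL$. For a locally closed embedding, $\iota_!$ is right exact and $\iota_*$ is left exact. So the direct image lies in degree $0$. Over $\greg$ the map $\iota$ is a closed embedding, where $F_j$ allows at most $j$ normal derivatives. From $\greg$ to $\fg$ the direct image is the sheaf-theoretic one. This gives (a). Part (b) is the strictness of projective direct images \cite[Th\'eor\`eme 5.3.1]{Sa1}, and (c) is \cite[Lemme 5.1.13]{Sa1}.
\end{proof}

The construction is equivariant for $G$ and for the scaling of $\fg$. So $M$ is a $G$-module of degree $n$. It also has an \emph{Euler grading}, well defined up to a global shift, in which linear functions have degree $1$ and constant vector fields have degree $-1$. Let $\ch\gr M$ be the character of $\gr M$ in which Euler degree $i$ in $\gr_jM$ has weight $q^{i+j}t^j$. Theorem \ref{t-ring} reduces to the following two propositions.

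\begin{prop}\label{p-ideal}
There are $S_n$-isomorphisms $\Hom_G(V^{\otimes n},\gr_jM)\cong\bigoplus_d(L^j_d)^*$. The summand $(L^j_d)^*$ has Euler degree $d_0-d$, for a constant $d_0$.
\end{prop}

\begin{prop}\label{p-char}
Up to a power of $q$, we have $\ch\gr M=\cH$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t-ring}]
We apply Schur--Weyl duality to Proposition \ref{p-ideal}. It shows that the left side of Theorem \ref{t-ring} involves only Schur functions with at most $m$ rows. It also shows that its evaluation at $z_1,\dots,z_m$ is $(\ch\gr M)_{\rm pol}$, up to a power of $q$. By Proposition \ref{p-char} and Theorem \ref{t-shuffle}, the theorem holds up to a power of $q$.

To fix this power, compare the coefficients of $t^0$. On the left, the highest power of $q$ is $q^\delta$, coming from $1\in L$. On the right, only the path $D$ of area $0$ contributes. Its north steps start at ranks in $[0,n-1]$ and its east steps at ranks in $[n,m+n-1]$. So every pair with $W$ before $S$ counts in $\dinv(D)$. These pairs correspond to the $\delta$ cells above $D$. Labels that increase with the rank give $\dinv(D,w)=\dinv(D)=\delta$, and no labeling gives more.
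\end{proof}

\subsection{The Hodge filtration and the powers of $\fa$}
Give $V$ the basis $1,x,\dots,x^{m-1}$, graded by degree, and let $\deg a_k=k$. Then $A\otimes V=A[x]/(a(x))$, and multiplication by $x$ is the companion matrix $C_a$. Put
$$\theta_k=\tr C_a^k\in A,\qquad \xi_k=C_a^k-\theta_k/m\in A\otimes\fg\qquad(1\le k\le m-1).$$
At each point of $\fc$, the $\xi_k$ form a basis of the centralizer of $C_a$ in $\fg$. For a finite-dimensional $G$-module $U$ of degree $n$, define
$$Q(U)=(A\otimes U)\Big/\sum_{k=1}^{m-1}\xi_k(A\otimes U).$$

\begin{lem}\label{l-slice}
The space $Q(U)$ is finite-dimensional, and there is an $A$-linear isomorphism $\Hom_G(U,M)\cong Q(U)^*$, natural in $U$. For $U=V^{\otimes n}$ it takes the Euler degree to the degree of a linear form on $Q(U)$, up to a constant.
\end{lem}

\begin{proof}
At a nonzero point of $\fc$, the polynomial $a$ has at least two distinct roots. So some polynomial in $C_a$ is an idempotent $p$ of rank $k$, with $0<k<m$. The matrix $p-k/m$ is a combination of the $\xi_i$. Its eigenvalues on $U$ lie in $\Z-kn/m$, so none is zero. Hence the finitely generated $A$-module $Q(U)$ is supported at $0$, and it is finite-dimensional.

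Now consider
$$\rho:PGL_m\times\fc\to\greg,\qquad (g,a)\mapsto gC_ag^{-1}.$$
This map is smooth and surjective. Its fibers are copies of $(\C[x]/(a))^\times/\C^\times$, so they are connected. Therefore $M=\Gamma(\greg,\cM)$ is the space of sections of $\rho^*\cM$ killed by the vector fields tangent to the fibers. Indeed, this descent statement is clear for a vector bundle on $\OO$, and $\cM|_{\greg}$ is a union of iterated extensions of such bundles.

We have $\rho^{-1}(\OO)=PGL_m\times\{0\}$, so by base change
$$\Gamma(\rho^*\cM)=\C[G]_n\otimes A^\vee .$$
Here $\C[G]_n$ is the degree $n$ part of $\C[G]$ under left translation. The module $A^\vee$ is the graded dual of $A$, that is, the $\cD$-module of delta functions at $0\in\fc$. A $G$-map from $U$ to this space has the form $v\mapsto(g\mapsto\phi(g^{-1}v))$ for a unique $\phi\in\Hom_A(A\otimes U,A^\vee)$. The vector fields tangent to the fibers are generated by the right translations by $\xi_1,\dots,\xi_{m-1}$. They kill the image of the map exactly when $\phi$ factors through $Q(U)$. Thus $\Hom_G(U,M)=\Hom_A(Q(U),A^\vee)=Q(U)^*$.

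Finally, let $\gamma_\tau$ multiply $x^i\in V$ by $\tau^i$, and let $\tau\cdot a$ have coefficients $\tau^ka_k$. Then $\tau C_a=\gamma_\tau C_{\tau\cdot a}\gamma_\tau^{-1}$. So scaling by $\tau$ lifts to $(g,a)\mapsto(g\gamma_\tau,\tau\cdot a)$. Substituting this in $\phi(g^{-1}v)$ shows that the Euler degree is the degree of $\phi$, up to a constant.
\end{proof}

\begin{lem}\label{l-ring}
There is a graded $S_n$-isomorphism $Q(V^{\otimes n})\cong L$ that takes $\fm^jQ(V^{\otimes n})$ to $\fa^jL$ for all $j$.
\end{lem}

\begin{proof}
We have $A\otimes V^{\otimes n}=A[x_1,\dots,x_n]/(a(x_1),\dots,a(x_n))$, and $\xi_k$ acts on this ring as multiplication by $p_k-\frac nm\theta_k$. So $Q=Q(V^{\otimes n})$ is a ring.

In $Q$, the sequences $(p_k)_{k\ge0}$ and $(\theta_k)_{k\ge0}$ both satisfy the linear recurrence with characteristic polynomial $a$. The equality $p_k=\frac nm\theta_k$ holds for $0\le k\le m-1$, hence for all $k$. Consequently
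$$1+a_2y^2+\dots+a_my^m=\exp\Big(-\sum_{k\ge1}\frac{\theta_ky^k}k\Big)=\prod_{j}(1-yx_j)^{m/n}.$$
Thus $p_1=0$, $a_k=c_k$ and $f_i=a(x_i)=0$ in $Q$, and we obtain a surjection $L\to Q$.

Conversely, the map $A[x_1,\dots,x_n]\to L$ given by $a_k\mapsto c_k$ sends $a(x_i)$ to $f_i=0$. By Newton's identities it sends $\theta_k$ to $\frac mnp_k$ for $k\le m$. So it induces the inverse map. The $\theta_k$ with $k\ge1$ generate $\fm$, and therefore $\fm Q=\fa Q$.
\end{proof}

\begin{lem}\label{l-depth}
We have $F_jM=\{v\in M:\fm^{j+1}v=0\}$.
\end{lem}

\begin{proof}
Identify $\fg^*$ with $\fg$, and let $(X,Y)$ be a point in the support of $\gr M$. Then $X$ is nilpotent, since $\cM$ is supported on $\pi(\tN)$. We have $[X,Y]=0$, since the vector fields of the $G$-action preserve each $F_jM$. The invariants $\tr Y^k$ raise $j$ and preserve the isotypic components of $\gr M$. These components are finite-dimensional by Lemma \ref{l-slice}. So the $\tr Y^k$ act locally nilpotently, and $Y$ is nilpotent too.

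Suppose $X$ has $\ell$ Jordan blocks. The reductive quotient of its centralizer in $\mathfrak{gl}_m$ has rank $\ell$, so the nilpotent elements have codimension $\ell$ in that centralizer. Hence the commuting nilpotent pairs with $X$ in a given orbit form a variety of dimension $m^2-\ell$. It follows that the part of the support with $X\notin\greg$ has dimension at most $m^2-2$.

By Proposition \ref{p-saito}(c), the support of every nonzero submodule of $\gr M$ has dimension $m^2-1$. So no nonzero element of $\gr M$ vanishes on $\greg$. In other words, an element of $F_iM$ that lies in $F_{i-1}\cM$ over $\greg$ already lies in $F_{i-1}M$. The lemma now follows from Proposition \ref{p-saito}(a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-ideal}]
By the three lemmas, $\Hom_G(V^{\otimes n},F_jM)$ is the part of $L^*$ killed by $\fa^{j+1}$. This is $(L/\fa^{j+1}L)^*$. Now take successive quotients.
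\end{proof}

\subsection{The character}
The complex $\cC$ leads to a formula that differs from $\cH$ in appearance. Such formulas are compared in \cite{Ma} through the shuffle algebra. We use the following case of a uniqueness argument of Negu\c{t} \cite{Neg}, and include the proof.

\begin{lem}\label{l-wheel}
Let $K$ be a symmetric Laurent polynomial in $z_1,\dots,z_m$ over $\mathbb{Q}(q,t)$, homogeneous of degree $n$. Suppose that:
\begin{enumerate}
\item[(a)] $K$ vanishes whenever three of the variables equal $(qty,ty,y)$ or $(qty,qy,y)$;
\item[(b)] for $0<k<m$, the total degree of $K$ in any $k$ of the variables is less than $kn/m+k(m-k)$;
\item[(c)] $K(q,q^2,\dots,q^m)=0$.
\end{enumerate}
Then $K=0$.
\end{lem}

\begin{proof}
For a partition $\mu$ of $m$, let $K_\mu(y_1,y_2,\dots)$ be obtained by specializing the variables to the strings $y_iq,y_iq^2,\dots,y_iq^{\mu_i}$. We prove $K_\mu=0$ by descending induction on $\sum\mu_i^2$. The base case $\mu=(m)$ is (c), and the last case $\mu=(1^m)$ is the lemma. Let $k=\mu_1<m$.

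First specialize only the first string. By (a), the result is divisible by the distinct factors
$$z-y_1q^it^{-1},\qquad z-y_1q^{i+1}t\qquad(1\le i<k),$$
where $z$ runs over the remaining variables. These give $2(k-1)(m-k)$ linear factors of $K_\mu$, counted with multiplicity.

Next let $j\ge2$ and $1\le i\le\mu_j$, and suppose $y_jq^i=y_1q^{k+1}$ or $y_jq^i=y_1$. Then the first and $j$-th strings can be regrouped into one string longer than $k$ and one shorter, possibly empty, string. So $K_\mu$ vanishes there by the induction hypothesis. This gives $2(m-k)$ further factors. They are distinct from each other and, as they do not involve $t$, from the earlier ones.

Each factor involves $y_1$ and one other $y_j$. So if $K_\mu\ne0$, its highest and lowest exponents of $y_1$ differ by at least $2k(m-k)$. On the other hand, (b) for $k$ and for $m-k$, together with homogeneity, places every exponent of $y_1$ strictly between $kn/m-k(m-k)$ and $kn/m+k(m-k)$. Hence $K_\mu=0$.
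\end{proof}

\begin{proof}[Proof of Proposition \ref{p-char}]
We compute the Euler characteristic of $\gr\cC$, as Proposition \ref{p-saito}(b) allows. Suppose an equivariant vector bundle on $\tN$ has character $g$ at the point $(B,0)$. By the Borel--Weil--Bott theorem, its Euler characteristic is $\sigma\big(g/\prod_{i<j}(1-qz_i/z_j)\big)$.

We have $\Omega^{e-r}(\log E)=\Omega^e(E)\otimes\bigwedge^rT(-\log E)$. The bundle $\Omega^e(E)\otimes\overline\cL$ has weight $z^bz_m/z_1$, up to a power of $q$. The weights of $T(-\log E)$ are
$$z_i/z_j\quad(i<j),\qquad q^{-1}z_j/z_i\quad(i+1<j),\qquad 1\quad(m-1\text{ times}).$$
The factor $\gr\cD_\fg$ contributes $(1-t)^{1-m}\prod_{i\ne j}(1-tz_i/z_j)^{-1}$. The term $\cC^{-r}$ carries an additional factor $(-qt)^r$, from its sign and its shifted filtration. Put
$$\Pi=\prod_{i\ne j}(1-qz_i/z_j)(1-tz_i/z_j),\qquad \Psi=\prod_{i<j}(1-qz_j/z_i)(1-tz_j/z_i)(1-qt\,z_i/z_j).$$
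Multiplying the contributions gives $\ch\gr M=K'/\Pi$ up to a power of $q$, while $\cH=K/\Pi$. Here
$$K=\sigma\Big(\frac{z^b\,\Psi}{\prod_{i<m}(1-qt\,z_i/z_{i+1})}\Big),\qquad
K'=\Big(\frac{1-qt}{1-t}\Big)^{m-1}\sigma\Big(\frac{z^b\,\Psi}{\prod_{i<m}(z_i/z_{i+1}-t)}\Big).$$
In both formulas the denominator divides $\Psi$. So $K$ and $K'$ are symmetric Laurent polynomials of degree $n$. We apply Lemma \ref{l-wheel} to $K'-q^{m-1}K$, viewing each term of $\sigma$ as an ordering of the variables.

(a) Draw an arrow $z\to z'$ of type $\kappa\in\{q,t,1/(qt)\}$ when $z=\kappa z'$. The three variables in (a) form a directed cycle with one arrow of each type. Each forward arrow makes one factor of $\Psi$ vanish. The denominator cancels only factors of a single type, and only between adjacent positions. Consider the arrow joining the first and the last of the three variables. If it points forward, its factor is not cancelled. If it points backward, the other two arrows point forward, and at most one of their factors is cancelled. So every term vanishes.

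(b) Multiply the variables in a set $I$ of $k$ positions by $\tau$. Then $\Psi/\prod_{i<j}(1-z_j/z_i)$ has degree $k(m-k)$ in $\tau$. In both $K$ and $K'$, the remaining factors have degree
$$\sum_{i\in I}b_i-\#\{i<m:i\in I,\ i+1\notin I\}=\frac{kn}m-\sum_{i\in I,\ i+1\notin I}(1-\eps_i)-\sum_{i\notin I,\ i+1\in I}\eps_i,$$
where the last two sums are over $0<i<m$. At least one of them is nonempty, so this degree is less than $kn/m$.

(c) At $(q,q^2,\dots,q^m)$, only the ordering $z_i=q^i$ has no forward arrow of type $q$. The ratio of the two surviving terms is
$$\Big(\frac{1-qt}{1-t}\cdot\frac{1-t}{q^{-1}-t}\Big)^{m-1}=q^{m-1}.$$
Hence $K'=q^{m-1}K$, and the proposition follows.
\end{proof}

\section{Proof that the Hilbert schemes give dinv and area}\label{s-curve}

Let $\Gamma=m\N+n\N$. Recall that $|\N\setminus\Gamma|=\delta$, and that $j\in\Gamma$ if and only if $2\delta-1-j\notin\Gamma$. The \emph{value set} of a fractional ideal $\Lambda\subset\C((s))$ of $R$ is the set of orders of its nonzero elements. Let $J^\nu$ be the variety of chains of fractional ideals
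$$\Lambda_0\supset\dots\supset\Lambda_r=s^n\Lambda_0,\qquad \dim\Lambda_{i-1}/\Lambda_i=\nu_i,$$
such that $\Lambda_0\cap R$ has the same codimension in $\Lambda_0$ and in $R$. This is an affine Springer fiber. The group $\C^\times$ acts on $J^\nu$ and on $\Hilb^\nu_k$ by scaling $s$. We quote the following result.

\begin{theo}[\cite{LS,GKM,Hik}]\label{t-paving}
The chains in $J^\nu$ with a given chain of value sets $P=(\Delta_0\supset\dots\supset\Delta_r)$ form an affine space $C_P$, which $\C^\times$ contracts to the chain spanned by monomials. These cells pave $J^\nu$, and
$$\sum_Pu^{\dim C_P}=u^\delta\,\langle\omega\PF(1/u,1),h_\nu\rangle .$$
\end{theo}

Let $S_\nu\subseteq S_n$ be the Young subgroup, and let $\nu^*$ be the reverse of $\nu$. For $k\in\Z$ put
$$\widehat H^\nu_k(u)=\sum_{d\le k}\sum_j\dim\,(L^j_d)^{S_\nu}\,u^{d-j}.$$
By Theorem \ref{t-ring}, the formula in Theorem \ref{t-curve} says that $H^\nu_k=\widehat H^\nu_k$. We deduce it from a functional equation and an inequality.

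\begin{prop}\label{p-RR}
The variety $\Hilb^\nu_k$ is paved by $\C^\times$-stable affine spaces with one fixed point each. For large $k$ we have $H^\nu_k=\sum_Pu^{\dim C_P}$. With $H^\nu_k=0$ for $k<0$, we have for all $k\in\Z$
\begin{equation}\label{e-RR}
u^{\delta-k}\big(H^\nu_k-H^\nu_{k-1}\big)=H^{\nu^*}_{2\delta-k}-H^{\nu^*}_{2\delta-k-1}.
\end{equation}
\end{prop}

\begin{prop}\label{p-ineq}
We have $H^\nu_k(1)\le\widehat H^\nu_k(1)$. If equality holds, then $(H^\nu_k-\widehat H^\nu_k)/(1-u)$ is a polynomial with nonnegative coefficients. If $H^\nu_k=\widehat H^\nu_k$, then the Chern classes of the tautological bundles generate $H^*(\Hilb^\nu_k,\C)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t-curve}]
By Theorem \ref{t-ring} and the symmetry $\PF(q,t)=\PF(t,q)$, the $S_n$-modules $L^j_d$ and $L^{\delta+j-d}_{2\delta-d}$ are isomorphic. Since $S_\nu$ and $S_{\nu^*}$ are conjugate, this says that $\widehat H$ satisfies \eqref{e-RR}. Hence so does $\Xi^\nu_k=H^\nu_k-\widehat H^\nu_k$. We have $\Xi^\nu_k=0$ for $k<0$. By Theorems \ref{t-ring} and \ref{t-paving}, we also have $\Xi^\nu_k=0$ for large $k$.

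Setting $u=1$ in \eqref{e-RR} shows that $\Xi^\nu_k(1)+\Xi^{\nu^*}_{2\delta-1-k}(1)$ does not depend on $k$. So this sum is always $0$. Both terms are nonpositive by Proposition \ref{p-ineq}, and hence both vanish.

Now the polynomials $\Theta^\nu_k=\Xi^\nu_k/(1-u)$ have nonnegative coefficients. They also satisfy \eqref{e-RR}, and vanish for $k<0$ and for large $k$. The same argument gives $\Theta^\nu_k(1)+\Theta^{\nu^*}_{2\delta-1-k}(1)=0$. Thus $\Theta^\nu_k=0$ and $H^\nu_k=\widehat H^\nu_k$. The last part of Proposition \ref{p-ineq} completes the proof.
\end{proof}

\subsection{The functional equation}
This is a parabolic form of the classical consequence of Riemann--Roch; compare \cite{ORS}.

\begin{proof}[Proof of Proposition \ref{p-RR}]
Put $\Lambda^\vee=\{v:v\Lambda\subseteq R\}$. By the symmetry of $\Gamma$, the ring $R$ is its own orthogonal complement for the pairing $\operatorname{Res}(s^{-2\delta}vv'\,ds)$. So $\Lambda^\vee$ is the orthogonal complement of $\Lambda$. If $\Lambda$ has value set $\Delta$, then $\Lambda^\vee$ has value set
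$$\Delta^\vee=\{j:2\delta-1-j\notin\Delta\}.$$
The map $(\Lambda_i)_i\mapsto(s^n\Lambda_{r-i}^\vee)_i$ is an isomorphism $J^\nu\to J^{\nu^*}$. It takes cells to cells and $\Lambda_0$ to $\Lambda_0^\vee$. Write
$$g_k(\Delta)=\#\{j>k:j\notin\Delta\},\qquad l_k(\Delta)=\#\{j<k:j\in\Delta\}.$$

Division by $s^k$ identifies $\Hilb^\nu_k$ with the closed subvariety of $J^\nu$ on which $s^k\in\Lambda_0^\vee$. Let $Y_P$ be its intersection with $C_P$. For large $N$, the group $T=(1+s\C[[s]])/(1+s^N\C[[s]])$ acts on $C_P$ by multiplication. Consider
$$\{(\Lambda_\bullet,v)\in C_P\times T: s^kv\in\Lambda_0^\vee\}.$$
The map $(\Lambda_\bullet,v)\mapsto(v\Lambda_\bullet,v)$ identifies this variety with $Y_P\times T$. It is empty if $k\notin\Delta_0^\vee$. Otherwise it is a bundle of affine spaces over $C_P$, with fibers of dimension $\dim T-g_k(\Delta_0^\vee)$. In that case $Y_P$ is smooth of codimension $g_k(\Delta_0^\vee)$ in $C_P$. As $\C^\times$ contracts $Y_P$ to a point, it is an affine space. This gives the paving, and
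\begin{equation}\label{e-cells}
H^\nu_k=\sum_{P:\ k\in\Delta_0^\vee}u^{\dim C_P-g_k(\Delta_0^\vee)}.
\end{equation}
The claim for large $k$ follows.

From now on $P$ runs over the cells of $J^{\nu^*}$. For each of them $\#\{j\ge k:j\notin\Delta_0\}-l_k(\Delta_0)=\delta-k$. We apply \eqref{e-cells} once through the duality and once directly, and obtain
$$u^{\delta-k}H^\nu_k=\sum_{P:\ k\in\Delta_0}u^{\dim C_P-l_k(\Delta_0)},\qquad H^{\nu^*}_{2\delta-1-k}=\sum_{P:\ k\notin\Delta_0}u^{\dim C_P-l_k(\Delta_0)}.$$
Note that $l_k(\Delta_0)=l_{k-1}(\Delta_0)+1$ if $k-1\in\Delta_0$, and $l_k(\Delta_0)=l_{k-1}(\Delta_0)$ otherwise. Splitting the sum below according to whether $k\in\Delta_0$, and then according to whether $k-1\in\Delta_0$, gives
$$\sum_Pu^{\dim C_P-l_k(\Delta_0)}=u^{\delta-k}H^\nu_k+H^{\nu^*}_{2\delta-1-k}=u^{\delta-k}H^\nu_{k-1}+H^{\nu^*}_{2\delta-k}.$$
This is \eqref{e-RR}.
\end{proof}

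\subsection{The inequality}
Let $\Delta$ be a subset of $\Gamma$ closed under adding $m$ and $n$. Call $x\in\Delta$ an \emph{$n$-generator} if $x-n\notin\Delta$, and define $m$-generators likewise. The $n$-generators of $\Gamma$ are $0,m,\dots,(n-1)m$. If $x\in\Delta$ and $x+m$ is an $n$-generator, then so is $x$.

Let $\Sigma_k\subset\C^n$ be the set of sequences $x=(x_1,\dots,x_n)$ with the following two properties.
\begin{enumerate}
\item[(1)] The $x_i$ are the $n$-generators of a set $\Delta=\Delta(x)$ as above, with $|\Gamma\setminus\Delta|=k$.
\item[(2)] There is no pair $i<j$ with $x_i=x_j+m$.
\end{enumerate}
Condition (2) says that each set $\Delta\setminus\{x_1,\dots,x_i\}$ is closed under adding $m$. So $\Sigma_k$ is the set of fixed points of $\Hilb^{(1^n)}_k$. The fixed points of $\Hilb^\nu_k$ form the set $\Sigma^\nu_k$ of $S_\nu$-orbits that meet $\Sigma_k$. Every $S_\nu$-invariant polynomial defines a function on $\Sigma^\nu_k$.

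We shall need the symmetrizer
$$\Sym_\nu g=\sum_{w\in S_\nu}w\Big(g\prod_{i<j}\frac{x_j-x_i+m}{x_j-x_i}\Big),$$
where the product runs over pairs in the same block of $\nu$. This is an $S_\nu$-invariant polynomial of degree at most $\deg g$. Its part of degree $\deg g$ is the sum of the permutations of the top part of $g$. On an orbit in $\Sigma_k^\nu$, the product vanishes exactly at the points that violate (2). Hence:
\begin{enumerate}
\item[$(*)$] the value of $\Sym_\nu g$ on such an orbit is a linear combination, with nonzero coefficients, of the values of $g$ at the points of $\Sigma_k$ in the orbit.
\end{enumerate}
The recursion in the next proof is modeled on that for interpolation polynomials \cite{Kn}.

\begin{lem}\label{l-interp}
Every function on $\Sigma^\nu_k$ is given by an $S_\nu$-invariant polynomial of degree at most $k$.
\end{lem}

\begin{proof}
By $(*)$, applied to a polynomial that is nonzero at just one point of $\Sigma_k$, it suffices to treat $\nu=(1^n)$. We use induction on $k$. The set $\Sigma_0$ is the single point $(0,m,\dots,(n-1)m)$. For $k\ge1$, let $\Sigma_{k,j}$ consist of the $x\in\Sigma_k$ for which $j$ is the largest index with $x_j\ne(j-1)m$. For such an $x$ we claim that
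$$x'=(x_j-n,x_1,\dots,x_{j-1},x_{j+1},\dots,x_n)\in\Sigma_{k-1}.$$

First, $x_j$ is not an $n$-generator of $\Gamma$. Otherwise $x_j=im$ with $i<j-1$, because the entries of $x$ are distinct. Then $(i+1)m\in\Delta$ is an $n$-generator of $\Gamma$, hence of $\Delta$. It is smaller than all the entries after $x_j$, so it precedes $x_j$. This contradicts (2). Thus $x_j-n\in\Gamma$.

Second, $x_j+m$ is not an $n$-generator of $\Delta$. Otherwise (2) gives $x_j+m=x_i=(i-1)m$ for some $i>j$, and $x_j$ would be an $n$-generator of $\Gamma$. Thus $x_j-n+m\in\Delta$, and $\Delta\cup\{x_j-n\}$ is closed under adding $m$ and $n$.

Finally, $x_j-n\notin\Delta$, so $x_j-n$ is not of the form $x_i+m$. Hence $x'$ satisfies (2), and the claim is proved.

The map $x\mapsto x'$ is affine and injective. By the induction hypothesis, every function on $\Sigma_{k,j}$ has the form $(x_j-(j-1)m)\,g(x')$ with $\deg g\le k-1$. Such a polynomial vanishes on $\Sigma_{k,i}$ for $i<j$. So we can prescribe the values on $\Sigma_{k,1},\dots,\Sigma_{k,n}$ in turn.
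\end{proof}

\begin{lem}\label{l-rel}
Let $h$ be a homogeneous $S_\nu$-invariant element of the ideal $(p_1,f_1,\dots,f_n)$. On $\Sigma^\nu_k$, it agrees with an $S_\nu$-invariant polynomial of smaller degree.
\end{lem}

\begin{proof}
The polynomial $p_1$ is constant on $\Sigma_k$. Fix $i$, and for $x\in\Sigma_k$ let $\Delta'=\Delta\setminus\{x_1,\dots,x_{i-1}\}$. Its $n$-generators are
$$(x'_1,\dots,x'_n)=(x_1+n,\dots,x_{i-1}+n,x_i,\dots,x_n).$$
Let $y_1,\dots,y_m$ be its $m$-generators. Summing $e^{\tau g}$ over $g\in\Delta'$ in two ways gives
$$\sum_{l=1}^me^{\tau y_l}=\frac{1-e^{m\tau}}{1-e^{n\tau}}\sum_{l=1}^ne^{\tau x'_l}.$$
So $\sum_ly_l^d$ is a fixed polynomial in $x$ of degree $d$, with top part $\frac mnp_d$. By Newton's identities, $\prod_l(x_i-y_l)$ is a fixed polynomial in $x$ of degree at most $m$, whose part of degree $m$ is $f_i$. It vanishes on $\Sigma_k$. Indeed, $\Delta'\setminus\{x_i\}$ is closed under adding $m$, so $x_i$ is one of the $y_l$.

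It follows that $h$ is the top part of a polynomial $g$ that vanishes on $\Sigma_k$. By $(*)$, the polynomial $\Sym_\nu g$ vanishes on $\Sigma^\nu_k$. Its top part is $|S_\nu|\,h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-ineq}]
Choose a homogeneous basis of $L^{S_\nu}$ adapted to the filtration by the ideals $\fa^jL$. Say that a basis element has type $(d,j)$ if it represents a nonzero element of $L^j_d$. We may lift such an element to a homogeneous polynomial of degree $d$ that is a sum of terms
\begin{equation}\label{e-lift}
p_{l_1}\cdots p_{l_j}\,h,\qquad l_1,\dots,l_j\ge1,\quad h\text{ invariant under }S_\nu .
\end{equation}
By Lemmas \ref{l-interp} and \ref{l-rel}, the lifts with $d\le k$ span the functions on $\Sigma^\nu_k$. There are $\widehat H^\nu_k(1)$ such lifts, and $|\Sigma^\nu_k|=H^\nu_k(1)$ by the paving. This proves the first claim. Assume now that equality holds, so that these lifts form a basis.

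By the paving, the equivariant cohomology $H^*_{\C^\times}(\Hilb^\nu_k,\C)$ is free over $H^*_{\C^\times}(\mathrm{pt},\C)=\C[\hbar]$. Restrict to the fixed points and set $\hbar=1$. By the localization theorem, this maps $H^{2i}_{\C^\times}$ isomorphically onto a space $\mathcal F_i$ of functions on $\Sigma^\nu_k$. We have $\mathcal F_i\subseteq\mathcal F_{i+1}$ and $\mathcal F_i\mathcal F_j\subseteq\mathcal F_{i+j}$, and $\dim\mathcal F_i$ is the coefficient of $u^i$ in $H^\nu_k/(1-u)$.

At a fixed point, the weights of $I_{i-1}/I_i$ are the entries in the $i$-th block of $x$. So an $S_\nu$-invariant polynomial of degree $d$ lies in $\mathcal F_d$. The power sums do better. The weights of $R/I_0$ are the elements of $\Gamma\setminus\Delta$, and telescoping gives
$$p_l(x)=\sum_{i=0}^{n-1}(im)^l+\sum_{g\in\Gamma\setminus\Delta}\big((g+n)^l-g^l\big).$$
The right side has degree $l-1$ in the weights $g$, so $p_l\in\mathcal F_{l-1}$. By \eqref{e-lift}, a lift of type $(d,j)$ lies in $\mathcal F_{d-j}$.

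Therefore $\dim\mathcal F_i$ is at least the number of basis elements with $d\le k$ and $d-j\le i$. This number is the coefficient of $u^i$ in $\widehat H^\nu_k/(1-u)$, which proves the second claim.

If $H^\nu_k=\widehat H^\nu_k$, these elements span $\mathcal F_i$ for every $i$. Each of them comes from a polynomial in $\hbar$ and the equivariant Chern classes of the tautological bundles. So these classes generate the equivariant cohomology over $\C[\hbar]$, and setting $\hbar=0$ gives the last claim.
\end{proof}

\section{Summary}\label{s-summ}

We have given two meanings to $\dinv$ and $\area$ on rational parking functions. They grade the ring $L$ through the powers of $\fa$, and they determine the Betti numbers of all the parabolic Hilbert schemes of $x^m=y^n$. The first statement is the character formula conjectured by Gorsky and Negu\c{t}. The second contains the Oblomkov--Rasmussen--Shende conjecture for torus knots.

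Our proofs use the rational shuffle theorem and do not reprove it. We also do not prove the finer sheaf-theoretic statement on the Hilbert scheme of the plane, \cite[Conjecture 1.1]{Ma}. On the combinatorial side, the sweep map turns $(\dinv,\area)$ into $(\area,\bounce)$, so the order along $\fa$ on $L^{S_n}$ is distributed like $\bounce$. A basis of $L^{S_n}$ indexed by Dyck paths might lead to the rational bounce path whose absence is noted in \cite{XZ}.

The polynomials $f_i$ make sense without coprimality, and we expect the following.

\begin{conj}
Let $m,n$ be any positive integers, let $g=\gcd(m,n)$, and put $L=\C[x_1,\dots,x_n]/(p_1,\dots,p_g,f_1,\dots,f_n)$. Then $\omega\Frob(\fa^jL/\fa^{j+1}L)$ is the sum of $\prod_Sz_{w(S)}$ over the parking functions of area $j$ whose path passes through all $g+1$ lattice points of the diagonal.
\end{conj}

The case $g=1$ is Theorem \ref{t-ring} at $q=1$. The conjecture also holds for $g=n$, where every $f_i$ is zero and $L$ is the classical coinvariant algebra.

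\end{document}
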